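\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\newtheorem*{introA}{Theorem~\ref{model}}
\newtheorem*{introB}{Theorem~\ref{class}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk*}{Remark}
\newtheorem*{qn*}{Question}
\numberwithin{equation}{section}

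\title{\em Irreducible hyperbolic free-by-cyclic groups are quasi-isometrically rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the mapping torus of an irreducible and atoroidal free group automorphism acts geometrically on a locally finite graph whose quasi-isometries all lie at bounded distance from automorphisms. In particular, it is a uniform lattice in its own quasi-isometry group. We deduce that any finitely generated group quasi-isometric to it is virtually a mapping torus of the same kind. This settles the irreducible case of the quasi-isometric rigidity problem for hyperbolic free-by-cyclic groups. The proof constructs a Dirichlet energy on the Gromov boundary and shows that all quasisymmetries preserve it up to a single constant.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be the mapping torus of a pseudo-Anosov homeomorphism of a punctured surface. The large-scale geometry of the free-by-cyclic group $\pi_1(M)$ is completely understood: Thurston puts a hyperbolic metric on $M$, and Schwartz \cite{Sch95} shows that every quasi-isometry of $\pi_1(M)$ comes from an isometry of $\mathbb H^3$. Most free group automorphisms are not induced by surface homeomorphisms, however. In rank at least $3$, a random one is {\it irreducible} and {\it atoroidal} \cite{TT16}, and its mapping torus is a word-hyperbolic group whose boundary is the Menger curve \cite{Bri00,KK00}.

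Mutanguha \cite{Mut21} characterized these mapping tori by their subgroups, deduced that having irreducible and atoroidal monodromy is a commensurability invariant, and conjectured that it is a quasi-isometry invariant among free-by-cyclic groups. The obstacle he singled out is the lack of a model space to play the role of $\mathbb H^3$. Our main result supplies such a space for each quasi-isometry class.

\begin{introA}
Let $G$ be the mapping torus of an irreducible and atoroidal free group automorphism. Then the quasi-isometry group $\QI(G)$ is a totally disconnected locally compact group containing $G$ as a uniform lattice. Moreover, there is a connected locally finite graph $Y$ such that
\begin{enumerate}
\item every finitely generated group quasi-isometric to $G$ acts properly and cocompactly on $Y$;
\item every quasi-isometry $Y\to Y$ is at bounded distance from an automorphism.
\end{enumerate}
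\end{introA}

With a common model available, we can recover the fibration from the geometry alone.

\begin{introB}
Let $G$ be the mapping torus of an irreducible and atoroidal free group automorphism. Any finitely generated group quasi-isometric to $G$ has a finite index subgroup that is the mapping torus of an irreducible and atoroidal free group automorphism.
\end{introB}

Mutanguha's conjecture is the special case where the second group is already known to be free-by-cyclic; it holds for endomorphisms too (Corollary~\ref{endo}). Whether free-by-cyclic groups form a quasi-isometrically rigid class is \cite[Problem~3.2]{AIM}, and M.~Kapovich asked this for the hyperbolic ones \cite[Section~4]{Kap14}. Nguyen \cite{Ngu26} recently gave counterexamples that contain $\ZZ^2$ and noted that the hyperbolic case remains open. Theorem~\ref{class} gives a positive answer when the monodromy is irreducible.

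\begin{rmk*}
We do not prove that quasi-isometric groups in this class are commensurable, and we do not treat reducible monodromies. See Section~\ref{questions}.
\end{rmk*}

Earlier work on these groups has concentrated on invariants. Hyperbolicity detects atoroidality \cite{Bri00}, the degree of polynomial growth is a quasi-isometry invariant \cite{Mac02}, and lamination depth is a commensurability invariant \cite{DGGMU}. The closest precedents for Theorem~\ref{model} are the theorems of Bourdon--Pajot \cite{BP00} and Xie \cite{Xie06} on Fuchsian buildings, whose boundaries are also Menger curves. There the model space is given in advance, and its boundary has an explicit Loewner metric. We have neither at our disposal, and we work instead with an energy for functions on the boundary.

The proof has three parts. First, we study affine actions of $G$ on an ultrapower of $\ell^2(G)$. A dimension count shows that point stabilizers in a fiber are finitely generated, which is reminiscent of Bergman's use of derivations to bound ranks \cite{Ber99}. Mutanguha's characterization then forces all point stabilizers in $G$ to be cyclic, unless $G$ has a fixed point. An entropy argument turns this into the statement that such an action cannot collapse a continuum in the boundary.

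Second, we combine that statement with the vanishing of the $\ell^2$-Betti numbers of $G$ to bound combinatorial $2$-moduli and compare energies at different scales. The moduli are those of Bourdon--Kleiner \cite{BK13}. The passage from such estimates to an energy follows Kusuoka--Zhou, Kigami and Murugan--Shimizu \cite{KZ92,Kig23,MS23}, with a formula in the style of \cite{BBM01}.

Third, we use that the boundary is one-dimensional. By a blow-up argument in the spirit of Cheeger \cite{Che99} and of work on martingale dimension \cite{Hin08}, almost all level sets of a harmonic function are totally disconnected. A definite part of its energy is therefore carried by a homotopically nontrivial map to the circle. Homeomorphisms preserve this nontriviality, and nontrivial maps cannot have small energy. So quasisymmetries distort energy by a uniformly bounded factor.
\newline

\noindent {\bf Outline.} Section~\ref{defs} fixes notation and lists the known results that we need. The three parts above occupy Sections~\ref{tempered}, \ref{energy} and \ref{harmonic}. We prove Theorem~\ref{model} in Section~\ref{qis} and Theorem~\ref{class} in Section~\ref{groups}. Section~\ref{questions} records what is left open.

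%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions and Preliminaries}\label{defs}

A {\bf free-by-cyclic group} is a mapping torus $F\rtimes_\phi\ZZ$, where $F$ is free of finite rank at least $2$. The {\bf monodromy} $\phi$ is {\bf atoroidal} if no nontrivial conjugacy class is periodic. An atoroidal automorphism is {\bf irreducible} if no nontrivial proper free factor has a periodic conjugacy class; this agrees with the usual definition \cite{DKL15}. Let $\cI$ be the class of free-by-cyclic groups with irreducible and atoroidal monodromy.

Fix $G\in\cI$ for the rest of the paper. Let $X$ be the universal cover of its presentation complex, a contractible $2$-complex with vertex set $G$, and write $\delta$ for the coboundary. Let $Z=\partial G$ and $\overline G=G\cup Z$. We use the following facts.

\begin{enumerate}
\item[(G1)] $G$ is torsion-free and hyperbolic \cite{Bri00}, and $Z$ is the Menger curve \cite{KK00}. So $Z$ is connected, locally connected, one-dimensional, and not separated by any finite set.
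\item[(G2)] Every finitely generated noncyclic subgroup of $G$ with Euler characteristic zero has finite index \cite[Theorem~4.3]{Mut21}.
\item[(G3)] The $\ell^2$-Betti numbers of $G$ vanish \cite[Theorem~1.39]{Luc02}. Hence $\delta:\ell^2C^1(X)\to\ell^2C^2(X)$ has dense image. As $G$ is nonamenable, any function $v$ on $G$ with $\delta v\in\ell^2$ is a constant plus an element of $\ell^2(G)$.
\item[(G4)] For distinct $\xi,\eta\in Z$, there are a quasiconvex {\it free} subgroup $H\le G$, whose limit set contains neither point, and an $H$-cocompact wall in $X$ with $\xi$ and $\eta$ on opposite sides \cite[Sections~4--6]{HW16}. Consequently $G$ is virtually compact special \cite{Ago13} and virtually retracts onto its cyclic subgroups \cite{HgW08}.
\end{enumerate}

We write $A\lesssim B$ for an inequality up to a constant that depends only on $G$ and on data already fixed, and $A\asymp B$ if both inequalities hold.

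Give $Z$ a visual metric $d(\xi,\eta)\asymp a^{(\xi|\eta)}$ of diameter $1$, where $0<a<1$. Balls are closed unless we say otherwise. The normalized Hausdorff measure $\nu$ is Ahlfors $Q$-regular for some $Q$ \cite{Coo93}, and there is a $G$-invariant measure $\sigma$ on distinct pairs with $d\sigma\asymp d(\xi,\eta)^{-2Q}d\nu\,d\nu$ \cite{Fur02}. Each element of $G$ is bi-Lipschitz on $Z$. Given $\xi\in Z$ and $0<t\le1$, moving the basepoint along a ray to $\xi$ gives $g\in G$ with
\begin{equation}\label{rescale}
d(g\eta,g\eta')\asymp\frac{t\,d(\eta,\eta')}{(t+d(\xi,\eta))(t+d(\xi,\eta'))}.
\end{equation}
We say that $g$ {\bf rescales} $B(\xi,t)$. Boundary extension identifies $\QI(G)$ with the group $L$ of quasisymmetric homeomorphisms of $Z$ \cite{Pau96}.

A {\bf continuum} is a compact connected set with more than one point. Any two points $\xi,\eta\in Z$ lie in a continuum of diameter $\lesssim d(\xi,\eta)$ \cite{BK05}. A probability measure $\mu$ on $Z$ is {\bf $N$-Frostman} if $\mu(B(\xi,t))\le Nt$ for all balls. A continuum of diameter $t$ carries a $(2/t)$-Frostman measure, obtained by lifting Lebesgue measure through a distance function.

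Let $S_n\subset G$ be the sphere of radius $n$. For $\xi\in Z$, make a Borel choice of geodesic ray $(\xi_n)_{n\ge0}$ from $1$ to $\xi$. To $x\in S_n$ assign a ball $B_x\subset Z$ of radius $r_n=C_0a^n$, centered at a point whose ray passes uniformly close to $x$. For $C_0$ large, $B_1=Z$, $\xi\in\frac12B_{\xi_n}$, and $B_y\subset B_x$ whenever $x$ lies on a geodesic from $1$ to $y$. For fixed $C$, the balls $CB_x$ with $x\in S_n$ have bounded overlap. Fix $D\ge1$ so that $|x^{-1}y|\le D$ whenever $x,y\in S_n$ and $2B_x$ meets $2B_y$. For $K\subset Z$ and $u:G\to\R^l$, set
\[
S_n(K)=\{x\in S_n: B_x\cap K\ne\emptyset\},\qquad \nabla u(x)=\max_{|y|\le D}|u(xy)-u(x)|.
\]
If $\mu$ is $N$-Frostman and supported in $K$, then Cauchy--Schwarz gives
\begin{equation}\label{vertical}
\Big|\int \big(u(\xi_{n+1})-u(\xi_n)\big)\,d\mu(\xi)\Big|\lesssim (Na^n)^{1/2}\,\|\nabla u\|_{\ell^2(S_n(K))}.
\end{equation}
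If $\xi,\eta$ lie in a continuum $\gamma$, then a chain of balls along $\gamma$ gives
\begin{equation}\label{horizontal}
|u(\xi_n)-u(\eta_n)|\le\sum_{x\in S_n(\gamma)}\nabla u(x).
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Tempered Actions}\label{tempered}

Fix a nonprincipal ultrafilter on $\mathbb N$ and let $\cH$ be the ultrapower of the real Hilbert space $\ell^2(G)$. The group $G$ acts on $\cH$ by the left regular representation $\pi$, and $\ell^\infty(G)$ acts by multiplication.

\begin{defn}
A {\bf tempered action} is an affine action $g\cdot\beta=\pi(g)\beta+b(g)$ of $G$ on $\cH$. Thus $b(gh)=b(g)+\pi(g)b(h)$.
\end{defn}

Fix a tempered action. The goal of this section is to show that, if it has no fixed point, then it separates measures on every continuum in $Z$.

\begin{lem}\label{rank}
If $F_0\le G$ is free of finite rank $r$, then the stabilizer in $F_0$ of any point of $\cH$ has rank at most $r$.
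\end{lem}
\begin{proof}
Let $S$ be a basis of $F_0$. After choosing right coset representatives, each $A\subset F_0$ defines an orthogonal projection $1_A$ of $\cH$. These projections are finitely additive and satisfy $\pi(g)1_A\pi(g)^{-1}=1_{gA}$. Acting on the first factor, we get such projections on any finite sum of tensor powers $\cH^{\otimes j}$ with $j\ge1$. We first show that every finite-dimensional subspace $V$ of such a sum satisfies
\begin{equation}\label{dim}
\sum_{s\in S}\dim(V\cap s^{-1}V)\le\dim V.
\end{equation}
Put $\tau_V(A)=\tr(P_V1_A)$, where $P_V$ is the projection onto $V$. This is additive in $A$ and monotone in $V$. Let $[s]$ be the set of reduced words starting with $s$, so that $F_0=[s^{-1}]\sqcup s^{-1}[s]$. For $V_s=V\cap s^{-1}V$ we get
\[
\dim V_s=\tau_{V_s}([s^{-1}])+\tau_{sV_s}([s])\le\tau_V([s^{-1}])+\tau_V([s]),
\]
and summing over $S$ proves \eqref{dim}.

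Now let $\Sigma\subset\cH$ be a nonempty finite set. The affine action extends to a linear action on $\R\oplus\cH$, with $g(1,\beta)=(1,g\cdot\beta)$. For large $k$, the vectors $(1,\beta)^{\otimes k}$ with $\beta\in\Sigma$ are linearly independent, by polynomial interpolation. Let $V$ be their span. Filter $(\R\oplus\cH)^{\otimes k}$ by the subspaces with at least $j$ factors in $\cH$. The filtration is invariant. Its $j$th quotient is $\R$ for $j=0$ and a sum of copies of $\pi^{\otimes j}$ otherwise. Let $V_j$ be the graded pieces of $V$. The $j$th graded piece of $V\cap s^{-1}V$ lies in $V_j\cap s^{-1}V_j$, so \eqref{dim} gives
\[
\sum_{s\in S}|\Sigma\cap s^{-1}\cdot\Sigma|\le\sum_{s\in S}\dim(V\cap s^{-1}V)\le r+\sum_{j\ge1}\dim V_j=r+|\Sigma|-1.
\]
Hence every finite connected subgraph of the Schreier graph of an orbit has first Betti number at most $r$. The stabilizer is the fundamental group of this Schreier graph.
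\end{proof}

The next proposition is where irreducibility enters.

\begin{prop}\label{stab}
If a noncyclic subgroup $H\le G$ fixes $\beta\in\cH$, then $G$ fixes $\beta$.
\end{prop}
\begin{proof}
Let $p:G\to\ZZ$ be the projection with kernel $F$. By (G4), there are a finite index subgroup $G_0$ and a homomorphism $q:G_0\to\ZZ$ that is nonzero on $H\cap G_0$. For large $N$, the homomorphism $Np+q$ is nonzero on $H\cap G_0$, and its kernel $F_0$ is finitely generated by openness of the BNS-invariant \cite{BNS87}. Then $F_0$ is free \cite{FH99,Bie81}.

Let $H_0$ be the stabilizer of $\beta$ in $G_0$. It is noncyclic, since $G$ is torsion-free, and it is an extension of $H_0\cap F_0$ by $\ZZ$. The free group $H_0\cap F_0$ has finite rank by Lemma~\ref{rank}. So $H_0$ is finitely generated with $\chi(H_0)=0$, and it has finite index by (G2). Each vector $g\cdot\beta-\beta$ is now invariant under a finite index subgroup. Applying \eqref{dim} to its span and a free subgroup of rank $2$ shows that it is zero.
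\end{proof}

For $0\ne v\in\cH$, define a probability measure $m_v$ on $\overline G$ by
\[
\int\varphi\,dm_v=\langle\varphi v,v\rangle/\|v\|^2,\qquad\varphi\in C(\overline G)\subset\ell^\infty(G).
\]
The map $v\mapsto m_v$ is equivariant and is continuous for the total variation norm.

Order the generators of $G$. A geodesic is {\bf ShortLex} if each finite subpath is the lexicographically first geodesic with its endpoints. Any two points of $Z$ are joined by such a geodesic.

\begin{lem}\label{entropy}
Let $\cK\subset\cH$ be compact. Let $\Sigma$ be the subshift formed by the labels of the ShortLex geodesics $(x_n)_{n\in\ZZ}$ with $x_0=1$ for which some $\beta\in\cH$ satisfies $x_n^{-1}\cdot\beta\in\cK$ for all $n$. If $\Sigma$ has positive topological entropy, then $G$ has a fixed point.
\end{lem}
\begin{proof}
Take an ergodic measure on $\Sigma$ with entropy $h>0$. Only boundedly many forward or backward ShortLex rays join $1$ to a given point of $Z$, so the laws of the endpoints $x_{\pm\infty}$ have no atoms. Almost surely, neither endpoint lies in the countable set $Z_0$ of points with nontrivial stabilizer.

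\begin{claim*}
Almost surely, $\beta$ is determined by $(x_n)_{n\ge0}$, and also by $(x_n)_{n\le0}$.
\end{claim*}
Suppose two points satisfy the condition for all $n\ge0$, and let $v\ne0$ be their difference. The vectors $\pi(x_n^{-1})v$ lie in a compact set. Pass to a subsequence along which $x_n^{-1}m_v$ converges in total variation, $x_n^{-1}\to\zeta$, and $x_n^{-1}x_\infty\to\zeta'$. Since $x_n^{-1}y\to\zeta$ for all $y\in\overline G\setminus\{x_\infty\}$, the limit measure gives mass at least $1/2$ to some $\zeta''\in\{\zeta,\zeta'\}$. So $x_n\zeta''$ is eventually one of the finitely many atoms of $m_v$ of mass at least $1/3$. Infinitely many $x_n$ then lie in one coset of the cyclic stabilizer of $\zeta''$, and $x_\infty\in Z_0$. The case $n\le0$ is the same. This proves the claim.

Suppose the law of $\beta$ has an atom $\beta_0$. By recurrence, almost surely on the event $\beta=\beta_0$, infinitely many $x_n$ with $n>0$ fix $\beta_0$. Since $x_\infty\notin Z_0$, the stabilizer of $\beta_0$ is noncyclic, and Proposition~\ref{stab} applies.

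Suppose instead that there are no atoms. Let $w=w_1w_2$ be the label of the path from $x_0$ to $x_{2n}$, cut in half. Sample two geodesics that share $w$ and are conditionally independent given $w$. Their points $\beta,\beta'$ are almost surely distinct. Sample $\zeta\in\overline G$ from $m_{\beta-\beta'}$. Writing $I$ for mutual information and $\mathrm H$ for Shannon entropy, the claim gives
\[
I(w;\zeta)\le I(w;\beta,\beta')\le2I(w;\beta)\le2I\big(w;(x_i)_{i\le0}\big)=2(\mathrm H(w)-2nh)=o(n).
\]
Using the labels after time $2n$ and the equivariance of $m_v$, we similarly get $I(w;x_{2n}^{-1}\zeta)=o(n)$. Thus both $\mathrm H(w_1\mid\zeta)$ and $\mathrm H(w_2\mid x_{2n}^{-1}\zeta)$ are at least $nh-o(n)$.

On the other hand, $x_n$ is uniformly close to a geodesic from $1$ to $\zeta$ or to one from $x_{2n}$ to $\zeta$. In the first case, $w_1$ belongs to a list of bounded length determined by $\zeta$. In the second, $w_2$ belongs to such a list determined by $x_{2n}^{-1}\zeta$. One of the cases has probability at least $1/2$. By the Shannon--McMillan theorem, each $w_i$ lies in a fixed set of size $e^{nh+o(n)}$ with probability $1-o(1)$. So one of the two conditional entropies is at most $nh/2+o(n)$, a contradiction.
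\end{proof}

For an $N$-Frostman measure $\mu$, define
\[
b(\mu)=\lim_{n\to\infty}\int b(\xi_n)\,d\mu(\xi).
\]
Since $b(xs)-b(x)=\pi(x)b(s)$, the $n$th increment is a sum over generators $s$ of terms $\pi(c_s)b(s)$, where $c_s$ is supported on $S_n$ and $\|c_s\|_2^2\lesssim Na^n$. Hyperbolic groups satisfy Haagerup's inequality: $\|\pi(c)\|$ is at most a polynomial in $n$ times $\|c\|_2$ for $c$ supported on $S_n$ \cite{dlH88}. So the limit exists, uniformly over $N$-Frostman measures, and the set of limits has compact closure $\cK_N$. By the same estimate, moving the points $\xi_n$ a bounded distance does not change the limit. Hence $b(g_*\mu)=g\cdot b(\mu)$.

\begin{prop}\label{separate}
Suppose $G$ has no fixed point, and let $d_0>0$. There are $N$ and $\epsilon>0$ such that every continuum of diameter at least $d_0$ carries $N$-Frostman measures $\mu,\mu'$ with $\|b(\mu)-b(\mu')\|\ge\epsilon$.
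\end{prop}
\begin{proof}
Otherwise there are continua $\gamma_k$ of diameter at least $d_0$ such that the values of $b$ on the $k$-Frostman measures on $\gamma_k$ are within $1/k$ of each other. After passing to a subsequence, $\gamma_k$ converges to a continuum $\gamma$ and these values converge to a point $\beta\in\cK_{2/d_0}$.

Let $x$ be a vertex on a geodesic joining two points of $\gamma$. For large $k$, the diameter of $x^{-1}\gamma_k$ exceeds a constant depending only on $G$. So $x^{-1}\gamma_k$ carries an $N_0$-Frostman measure, with $N_0$ independent of $x$. The image of this measure under $x$ is $k$-Frostman for large $k$. Hence $x^{-1}\cdot\beta\in\cK_{N_0}$.

Fix $\eta\in\gamma$ and a large $C$. There are $\gtrsim a^{-n}$ points of $\gamma$ at distance at least $d_0/4$ from $\eta$ and at least $Ca^n$ from each other. The ShortLex geodesics from $\eta$ to these points meet a fixed finite set, so a definite proportion of them share a vertex. They reach distinct vertices $n$ steps later. The subshift associated to $\cK_{N_0}$ therefore has positive entropy, contradicting Lemma~\ref{entropy}.
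\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Energy on the Boundary}\label{energy}

Fix a small $d_0>0$, and let $\cC$ be the compact space of continua of diameter at least $d_0$. A function $\rho:S_n\to[0,\infty)$ is {\bf admissible} for a family of continua if $\sum_{x\in S_n(\gamma)}\rho(x)\ge1$ for every member $\gamma$. The {\bf modulus} $M_n$ is the least value of $\|\rho\|_2^2$ among functions admissible for $\cC$.

We have $\inf M_n>0$. Indeed, for small $d_0$ the moduli of the curves in $\cC$ are submultiplicative up to a constant \cite[Section~3]{BK13}, so otherwise they would decay exponentially. The Ahlfors regular conformal dimension of $Z$, which is the critical exponent for these moduli \cite{Car13}, would then be less than $2$. This would make the first $\ell^2$-cohomology of $G$ nonzero \cite{BP03}, contrary to (G3).

A continuum {\bf crosses} the annulus $A(\xi,t)=\{t<d(\xi,\cdot)<2t\}$ if it meets both $\{d(\xi,\cdot)\le t\}$ and $\{d(\xi,\cdot)\ge2t\}$.

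\begin{lem}\label{annulus}
If $n-j$ is large, there is a function $\rho$ on $S_n$ that is admissible for the continua crossing $A(\xi,a^j)$, is supported on $\{x:B_x\subset A(\xi,a^j)\}$, and has $\|\rho\|_2^2\lesssim M_{n-j}$.
\end{lem}
\begin{proof}
Let $g$ rescale $B(\xi,a^j)$. A crossing continuum has a subcontinuum in the middle third of the annulus whose $g$-image lies in $\cC$, provided $d_0$ was chosen small. On the middle third, the $g$-image of a ball of level $n$ meets boundedly many balls of level $n-j$, and conversely. Pull back an optimal function for $M_{n-j}$ by summing over these incidences.
\end{proof}

For a probability measure $P$ on $\cC$, let $\|P\|_n^2=\sum_{x\in S_n}P(x\in S_n(\gamma))^2$. If $\rho$ is admissible for $\cO\subset\cC$, then
\begin{equation}\label{dual}
P(\cO)\le\|\rho\|_2\|P\|_n.
\end{equation}
By convex duality, the least value of $\|P\|_n^2$ is $1/M_n$.

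\begin{lem}\label{random}
There are $n_k\to\infty$ and probability measures $P_k\to P$ on $\cC$ such that $\|P_k\|_{n_k}^2=1/M_{n_k}$ and $M_j\lesssim M_{n_k}$ for $j\le n_k$. Moreover, $\sup_n\|P\|_n<\infty$ and $P(\xi\in\gamma)=0$ for every $\xi\in Z$.
\end{lem}
\begin{proof}
If $M_n$ is unbounded, let the $n_k$ be its record times. Otherwise any sequence will do, since $\inf M_n>0$. Choose optimal $P_k$ and pass to a convergent subsequence. For $j$ with $4a^j<d_0$ and large $k$, Lemma~\ref{annulus} and Cauchy--Schwarz give
\[
P_k\big(\gamma\text{ meets }B(\xi,a^j)\big)^2\lesssim M_{n_k}\sum_{x\in S_{n_k},\ B_x\subset A(\xi,a^j)}P_k(x\in S_{n_k}(\gamma))^2.
\]
The right side has bounded sum over any family of annuli with bounded overlap. Sum it over an $a^j$-net of centers $\xi$, and separately over $j$ for a fixed $\xi$. Both bounds pass to $P$ if we use open balls, and they give the two remaining assertions.
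\end{proof}

Fix these measures. The next lemma turns a tempered action into admissible functions.

\begin{lem}\label{test}
Suppose a tempered action has no fixed point. There are a compact set $K\subset Z$, an open set $\cO\subset\cC$ of continua in $K$ with $P(\cO)>0$, a set $U\subset G$ whose closure in $\overline G$ misses $K$, unit vectors $w_1,\dots,w_l\in1_U\cH$, and $\epsilon>0$ with the following property. Put $u_\infty(x)=(\langle b(x),w_q\rangle)_{q\le l}$. For every $C$ there is $i_0$ such that, if $n\ge i_0$ and $u:G\to\R^l$ satisfies
\[
|u-u_\infty|\le\epsilon\text{ on }S_{i_0},\qquad\|\nabla u\|_{\ell^2(S_i(K))}\le C(1+i)\text{ for }i\le n,
\]
then the restriction of $\nabla u/\epsilon$ to $S_n(K)$ is admissible for $\cO$.
\end{lem}
\begin{proof}
By Proposition~\ref{separate}, there are $N$ and a compact set $\mathcal D\subset\cH\setminus\{0\}$ such that each $\gamma\in\cC$ carries $N$-Frostman measures with $b(\mu)-b(\mu')\in\mathcal D$. By Lemma~\ref{random} and Fubini's theorem, some $\gamma_0$ in the support of $P$ has $m_v(\gamma_0)=0$ for a dense set of $v\in\mathcal D$, and hence for all. By compactness, $\gamma_0$ has an open neighborhood $V\subset\overline G$ with $m_v(\overline V)\le1/2$ for all $v\in\mathcal D$.

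Let $U=G\setminus V$, let $K\subset V$ be a compact neighborhood of $\gamma_0$ in $Z$, and let $\cO$ consist of the members of $\cC$ in the interior of $K$. The compact set $1_U\mathcal D$ misses $0$. So we can choose the $w_q$ and $\epsilon$ with $|(\langle v,w_q\rangle)_q|\ge5\epsilon$ for all $v\in\mathcal D$.

Let $\gamma\in\cO$, with measures $\mu,\mu'$ as above. If $i_0$ is large, independently of $\gamma$, then $|\int u_\infty(\xi_{i_0})\,d(\mu-\mu')|\ge4\epsilon$. The same integral of $u$ has norm at least $2\epsilon$. If $i_0$ is also large in terms of $C$, then \eqref{vertical} gives $|\int u(\xi_n)\,d(\mu-\mu')|\ge\epsilon$. Now apply \eqref{horizontal}.
\end{proof}

Gromov products between $U$ and $K$ are bounded. Hence, for each $i$:
\begin{equation}\label{aligned}
\text{on }U\times S_i(K),\ (g,x)\mapsto g^{-1}x\text{ is boundedly-to-one and }|g^{-1}x|=|g|+i+O(1),
\end{equation}
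with bounds independent of $i$.

For $f\in L^2(\nu)$, let $f_x$ be the mean of $f$ on $B_x$ and let $e(x)^2$ be the mean of $|f-f_x|^2$ on $B_x$. Set $E_n(f)=\sum_{x\in S_n}e(x)^2$, and $E_n=E_0$ for $n<0$. Balls of nearby vertices lie in a common ball a bounded number of levels up. So for $v(x)=f_x$ and some constant $c$,
\begin{equation}\label{means}
E_{n+1}(f)\lesssim E_n(f),\qquad\|\nabla v\|_{\ell^2(S_n)}^2\lesssim E_{n-c}(f).
\end{equation}

\begin{thm}\label{estimates}
The moduli $M_n$ are bounded, and $E_j(f)\lesssim E_n(f)$ for all $f\in L^2(\nu)$ and $j\le n$.
\end{thm}
\begin{proof}
{\it The moduli.} We first show that $\delta:\ell^2C^1(X)\to\ell^2C^2(X)$ is not onto. As $G$ has cohomological dimension $2$, some finitely supported integral cochain $\alpha$ is nonzero in $H^2_c(X;\ZZ)$. Suppose $\alpha=\delta\omega$ with $\omega\in\ell^2$. Modulo $\ZZ$, the cochain $\omega$ is the coboundary of a map $G\to\R/\ZZ$. Embed $\R/\ZZ$ in the plane and apply (G3) to both coordinates. We find $v\in\ell^2(G)$ such that $\omega-\delta v$ is integral, and hence finitely supported. This contradicts the choice of $\alpha$.

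The image of $\delta$ is dense, so there are unit vectors $\omega_k\perp\ker\delta$ with $\delta\omega_k\to0$. Let $b_k(x)(g)=\omega_k(g^{-1}[1,x])$, where $[1,x]$ is a fixed edge path. The ultralimit $b$ defines a tempered action. It has no fixed point, because each $\omega_k$ is at distance $1$ from $\delta\ell^2(G)$.

Apply Lemma~\ref{test} with $u=u_\infty$. We have $|\langle b(xy)-b(x),w_q\rangle|\le\|1_{x^{-1}U}b(y)\|$, and the sets $x^{-1}U$ with $x\in S_i(K)$ have bounded overlap by \eqref{aligned}. So $\|\nabla u\|_{\ell^2(S_i(K))}$ is bounded in $i$. Then \eqref{dual} gives $P_k(\cO)\lesssim M_{n_k}^{-1/2}$ for large $k$. Since $\liminf P_k(\cO)\ge P(\cO)>0$, the $M_{n_k}$ are bounded, and so are the $M_n$.

{\it The energies.} Suppose the inequality fails. We get sequences $f$ and $j\le n$, indexed by a suppressed $k$, with $\max_{i\le n}E_i=E_j=1$ and $E_n\to0$, where $E_i=E_i(f)$. By \eqref{means}, we can let $m\to\infty$ so slowly that $\sum_{i=n}^{n+4m}E_i\to0$. Put
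\[
\chi_t=\max(0,1-|t-j|/m),\qquad T^2=\sum_{t\ge0}\chi_t^2E_t\ge1.
\]
Since $|\chi_t-\chi_{t+i}|\le|i|/m$ and at most $2m$ of the $\chi_t$ are nonzero,
\begin{equation}\label{shift}
T^{-2}\sum_{t\ge0}\chi_t^2E_{t+i}\lesssim(1+|i|)^2\qquad\text{for }i\le n-j+3m.
\end{equation}
With $v(x)=f_x$, define
\begin{equation}\label{cocycle}
b_k(x)(g)=T^{-1}\chi_{|g|}\big(v(g^{-1}x)-v(g^{-1})\big).
\end{equation}
For fixed $x$ this is bounded in $\ell^2(G)$, by \eqref{means} and \eqref{shift}. The cocycle identity holds up to an error of norm $O(m^{-1/2})$. So the ultralimit $b$ defines a tempered action.

We check that it has no fixed point. Suppose $\beta=(\beta_k)$ is one. Then $b_k(x)=\beta_k-\pi(x)\beta_k+R_k(x)$, where $\|R_k(x)\|\to0$ along the ultrafilter for each $x$. For $h,y\in G$, this says
\[
T^{-1}\chi_{|h|}v(y)=c_h-\beta_k(y^{-1})+R_k(h^{-1}y)(h^{-1}),
\]
where $c_h$ does not depend on $y$. Fix $i$ and let $C(h)=\{\xi_{|h|+i}:\xi\in B_h\}$. Its elements $y$ satisfy $|h^{-1}y|\le i+D$, and the sets $C(h)$ have bounded overlap, independently of $i$. Ahlfors regularity gives, for any constant $c'$,
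\[
e(h)^2\lesssim a^{Qi}\sum_{y\in C(h)}\big(e(y)^2+|v(y)-c'|^2\big).
\]
Multiply by $T^{-2}\chi_{|h|}^2$, choose $c'$ to cancel $c_h$, sum over $h$, and take the ultralimit. This gives $1\lesssim a^{Qi}((1+i)^2+\|\beta\|^2)$, which is false for large $i$.

Apply Lemma~\ref{test} to this action. Represent $w_q$ by unit vectors $w_{q,k}$ supported in $U$, and let $u_k(x)=(\langle b_k(x),w_{q,k}\rangle)_q$. Then $u_k\to u_\infty$ pointwise along the ultrafilter. By Cauchy--Schwarz, \eqref{aligned} and \eqref{means}, with a larger $c$,
\[
\|\nabla u_k\|^2_{\ell^2(S_i(K))}\lesssim T^{-2}\sum_{g\in U}\sum_{x\in S_i(K)}\chi_{|g|}^2\nabla v(g^{-1}x)^2\lesssim T^{-2}\sum_{t\ge0}\chi_t^2E_{t+i-c}.
\]
Let $n'=n-j+2m$. The right side is $\lesssim(1+i)^2$ for $i\le n'$, and it tends to $0$ for $i=n'$ by the choice of $m$. Lemma~\ref{test} and \eqref{dual} now give $P(\cO)\le o(1)\|P\|_{n'}$, contradicting Lemma~\ref{random}.
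\end{proof}

Let $W=\{f\in L^2(\nu):\sup_nE_n(f)<\infty\}$ and $\cA=W\cap C(Z)$. For $f,f'\in W$, define the {\bf energy measure} $\Gamma(f,f')$ by the ultralimit
\[
\int\varphi\,d\Gamma(f,f')=\lim_n\frac1n\iint_{d(\xi,\eta)>a^n}\varphi(\xi)\big(f(\xi)-f(\eta)\big)\big(f'(\xi)-f'(\eta)\big)\,d\sigma,\qquad\varphi\in C(Z).
\]
Its total mass is the {\bf energy} $\cE(f,f')$. Write $\Gamma(f)=\Gamma(f,f)$ and $\cE(f)=\cE(f,f)$.

Up to constants, $E_n(f)$ lies between the values of $r^{-2Q}\iint_{d\le r}|f(\xi)-f(\eta)|^2d\nu\,d\nu$ at $r=r_n/2$ and $r=2r_n$. Summing over levels shows that $\cE(f)$ is comparable to the ultralimit of the averages of $E_0(f),\dots,E_n(f)$. We obtain three properties.
\begin{enumerate}
\item[(E1)] $\cE(f)\asymp\sup_nE_n(f)$, by Theorem~\ref{estimates}. So $W/\R$ is a Hilbert space. If functions of bounded energy converge weakly in $L^2$, then their limit is in $W$ and they converge weakly in $W$.
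\item[(E2)] $g_*\Gamma(f\circ g)=\Gamma(f)$ for $g\in G$. Indeed, $g$ preserves $\sigma$ and changes the domain of integration by boundedly many scales.
\item[(E3)] $\Gamma(f,f')$ vanishes on any open set where $f$ is locally constant. If $f\in\cA^l$ and $\theta$ is smooth, then $\theta(f)\in\cA$ and $\Gamma(\theta(f),f')=\sum_i\partial_i\theta(f)\,\Gamma(f_i,f')$. Both statements hold because pairs at a definite distance do not contribute to the limit.
\end{enumerate}
If $(\varphi_x)$ is a finite partition of unity in $W$ with $\cE(\varphi_x)\le C$, then for any constants $c_x$,
\begin{equation}\label{partition}
\cE\Big(\sum c_x\varphi_x\Big)=-\frac12\sum_{x,y}(c_x-c_y)^2\cE(\varphi_x,\varphi_y)\le C\sum(c_x-c_y)^2,
\end{equation}
where the last sum is over pairs whose supports meet.

\begin{lem}\label{cutoff}
For every $C$ there is $C'$ with the following property. If $K\subset Z$ has diameter at most $Ct$, then some $\varphi\in\cA$ with $0\le\varphi\le1$ and $\cE(\varphi)\le C'$ equals $1$ on $K$ and vanishes outside the $t$-neighborhood of $K$.
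\end{lem}
\begin{proof}
We first find such functions in $W$. Take $\rho$ from Lemma~\ref{annulus}. Let $f_n(\eta)$ be the infimum of $\min(1,\sum_{S_n(\gamma)}\rho)$ over continua $\gamma$ joining $\eta$ to $B(\xi,a^j)$. This function is $0$ on $B(\xi,a^j)$ and $1$ outside $B(\xi,2a^j)$. Nearby points lie in small continua, so $E_n(f_n)\lesssim\|\rho\|_2^2$. By Theorem~\ref{estimates}, $E_i(f_n)\lesssim1$ for $i\le n$. A weak limit in $L^2$ has bounded energy, and subtracting it from $1$ gives a cutoff for the ball. For general $K$, take the maximum of boundedly many of these.

To gain continuity, we argue as in \cite{Kig23}. Let $J(f)=\lim_{t\to0}\sup_{d(\xi,\eta)<t}|f(\xi)-f(\eta)|$. Averaging $k$ cutoffs with separated transition regions gives a cutoff with $J\le1/k$ and energy bounded in terms of $k$. Normalizing such cutoffs gives partitions of unity $(\varphi_x)_{x\in S_n}$, supported in the balls $2B_x$, with $J(\varphi_x)\lesssim1/k$ and bounded energies. Fix a large $k$.

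Suppose $f\in W$ is bounded and $J(f)\le\epsilon$, where $\epsilon>0$. For large $n$, the function $f'=\sum_{x\in S_n}f_x\varphi_x$ satisfies $\|f'-f\|_\infty\le2\epsilon$ and $J(f')\le\epsilon/2$. These functions converge to $f$ in $L^2$, with bounded energy by \eqref{means} and \eqref{partition}. By (E1) and Mazur's lemma, their convex combinations come arbitrarily close to $f$ in energy, and they satisfy the same two bounds. Start with a cutoff with $J\le1/20$ and iterate. We converge, uniformly and in energy, to a continuous function of bounded energy within $1/5$ of that cutoff. Truncate it.
\end{proof}

So there are partitions of unity in $\cA$, and membership in $\cA$ is a local condition. By (E3), the average of $k$ cutoffs for concentric balls with separated transition regions has energy $\lesssim1/k$. We call these {\bf logarithmic cutoffs}.

\begin{lem}\label{lower}
There is $\lambda>2$ such that the following hold. In (1) and (2), $f\in\cA$ satisfies $f\le0$ on a continuum $K_0$ and $f\ge1$ on a continuum $K_1$.
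\begin{enumerate}
\item If $K_0,K_1$ have diameter at least $t$ and lie in a ball of radius $Ct$, then $\cE(f)\ge c(C)>0$.
\item If $K_0,K_1$ cross $A(\xi,t)$, then $\Gamma(f)(\{t/\lambda<d(\xi,\cdot)<\lambda t\})\gtrsim1$.
\item If $w:Z\to S^1\subset\R^2$ has coordinates in $\cA$ and is not null-homotopic, then $\cE(w)\gtrsim1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) By rescaling and (E2), we may assume the diameters are bounded below in terms of $C$. Take Frostman measures $\mu_i$ on $K_i$. Summing \eqref{vertical} for $v(x)=f_x$ gives $|\int f\,d\mu_i-\int f\,d\nu|\lesssim\cE(f)^{1/2}$.

(2) Truncate $f$ smoothly so that $0\le f\le1$. For large $\lambda$, logarithmic cutoffs give a function $0\le\psi\le1$ of arbitrarily small energy that equals $1$ on the closure of $A(\xi,t)$ and is supported in the larger annulus $A'$. Apply (1) to $\psi f$ and to subcontinua of the $K_i$. This gives $1\lesssim\Gamma(f)(A')+\cE(\psi)$.

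(3) This is the argument of \cite{BN95}. Rescaling and using $E_0\lesssim\cE$, we see that the mean square oscillation of $w$ on any ball is $\lesssim\cE(w)$. Let $w_t(\xi)$ be the average of $w$ against $\max(0,t-d(\xi,\cdot))\,\nu$. If $\cE(w)$ is small, then $|w_t|\ge1/2$ everywhere. As $t$ runs from $0$ to $\infty$, the maps $w_t/|w_t|$ form a homotopy from $w$ to a constant.
\end{proof}

\begin{lem}\label{bounded}
For each $h\in L$ there is $C_h$ such that $f\circ h\in\cA$ and $\cE(f\circ h)\le C_h\cE(f)$ for all $f\in\cA$.
\end{lem}
\begin{proof}
By quasisymmetry, the diameter of $h^{-1}B_x$ is at most a constant, depending on $h$, times its distance from the complement of $h^{-1}(2B_x)$. Lemma~\ref{cutoff} gives partitions of unity $(\varphi_x)_{x\in S_n}$, supported in the sets $h^{-1}(2B_x)$, with energies bounded in terms of $h$. The functions $\sum f_x\varphi_x$ converge uniformly to $f\circ h$. Apply \eqref{partition}, \eqref{means} and (E1).
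\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Harmonic Functions}\label{harmonic}

Let $\Omega$ be a proper open subset of $Z$, and let $u:\Omega\to\R$ agree locally with members of $\cA$. We call $u$ {\bf harmonic} if $\int d\Gamma(u,\varphi)=0$ for all $\varphi\in\cA$ compactly supported in $\Omega$. We call $u$ {\bf monotone} if no component of a set $\{u>c\}$ or $\{u<c\}$ is relatively compact in $\Omega$. A function is harmonic on a ball if it is so on a neighborhood.

\begin{lem}\label{regular}
After enlarging $\lambda$, there is $\Lambda>1$ such that the following hold.
\begin{enumerate}
\item Harmonic functions are monotone.
\item If $u$ is monotone on $\Omega\supset B(\xi,R)$ and $R\ge\lambda t$, then
\[\osc(u,B(\xi,t))^2\log(R/t)\lesssim\Gamma(u)(B(\xi,R)).\]
\item Let $u_k$ be harmonic on balls $\Lambda B_k$, with $\Gamma(u_k)(\Lambda B_k)$ bounded, and let $g_k$ rescale $\Lambda B_k$. After passing to a subsequence, there are a compact set $N$ and an open set $\Omega$ with $g_kB_k\subset N\subset\Omega\subset g_k(\Lambda B_k)$. Up to additive constants, $u_k\circ g_k^{-1}$ converges to a harmonic function on $\Omega$, both uniformly and in energy on compact sets.
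\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $V$ be a relatively compact component of $\{u>c\}$. Choose a smooth nondecreasing $\theta$, vanishing near $(-\infty,c]$, such that $\varphi=1_V\theta(u)$ is not zero. Then $\varphi\in\cA$, and harmonicity gives $\int_V\theta'(u)\,d\Gamma(u)=0$. So $\cE(\varphi)=0$, which is impossible.

(2) Suppose $p,p'\in B(\xi,t)$ and $u(p)<c<c'<u(p')$. By monotonicity, there are continua in $\{u<c\}$ and $\{u>c'\}$ that cross every annulus between radii $t$ and $R/2$. Sum Lemma~\ref{lower}(2) over disjoint annuli.

(3) By \eqref{rescale}, $g_k(\Lambda B_k)$ contains a ball of definite radius about the image of the center, while $g_kB_k$ has diameter $\lesssim1/\Lambda$. For large $\Lambda$ we can therefore take $\Omega$ to be an open ball with $2\lambda\Omega\subset g_k(\Lambda B_k)$. Part (2) gives boundedness and equicontinuity. If $u$ is harmonic and $\varphi$ is a cutoff, then testing against $\varphi^2u$ gives $\cE(\varphi u)=\int u^2d\Gamma(\varphi)$. Applied to differences, this upgrades uniform convergence to convergence in energy.
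\end{proof}

\begin{lem}\label{dirichlet}
Let $K\subset Z$ be a nonempty closed union of continua whose diameters are bounded below, and let $f\in\cA$. Among members of $\cA$ that agree with $f$ on $K$, there is one of least energy. It is harmonic on $Z\setminus K$.
\end{lem}
\begin{proof}
Given a competitor $f'$, consider the competitors $u$ with $\cE(u)\le\cE(f')$ and $\osc(u,\gamma)\le\osc(f',\gamma)$ for all continua $\gamma$. They form a compact set in the uniform norm, so by (E1) one of them has least energy. This $u$ is monotone off $K$. Otherwise, form $\varphi$ as in the proof of Lemma~\ref{regular}(1), with $0\le\theta'\le1$. Then $u-\varphi$ has smaller energy, and its image on each continuum is contained in that of $u$.

So there is a minimizing sequence of monotone competitors $u$. Given $\epsilon>0$ and $p\in Z$, the component of $\{u\ge u(p)-\epsilon\}$ through $p$ meets $K$. Extend it by a small continuum in $K$. By uniform continuity of $f$, the point $p$ lies in a continuum in $\{u\ge u(p)-2\epsilon\}$ whose diameter is bounded below in terms of $\epsilon$, $f$ and $K$. The same holds for $-u$. The proof of Lemma~\ref{regular}(2) now shows that the sequence is equicontinuous. Any uniform limit is a minimizer.
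\end{proof}

The next proposition is where we use that $Z$ is one-dimensional. It fails for the round $2$-sphere.

\begin{prop}\label{area}
If $u=(u_1,u_2):\Omega\to\R^2$ is harmonic, then $u(\Omega)$ has zero area.
\end{prop}
\begin{proof}
Let $\mu=\Gamma(u_1)+\Gamma(u_2)$ and write the matrix of measures $(\Gamma(u_i,u_j))$ as $A\mu$. If $\lambda B\subset\Omega$, then applying Lemma~\ref{regular}(2) in the two eigendirections of $\int_{\lambda B}A\,d\mu$ gives
\begin{equation}\label{det}
\area u(B)\lesssim\Big(\det\int_{\lambda B}A\,d\mu\Big)^{1/2}\le\mu(\lambda B).
\end{equation}
Suppose $u(N)$ has positive area for some compact $N\subset\Omega$. For large $n$, consider the balls $B=\lambda B_x$ with $x\in S_n(N)$, and let $A_B$ be the $\mu$-mean of $A$ on $\Lambda B$. The sum of the $\mu(\Lambda B)$ is bounded. The sum of the $\int_{\Lambda B}|A-A_B|\,d\mu$ tends to $0$, as one sees by approximating $A$ by a continuous function. The sum of the $(\det\int_BA\,d\mu)^{1/2}$ is bounded below by \eqref{det}. So we can choose one ball $B$ for each large $n$ with
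\[
\Big(\det\int_BA\,d\mu\Big)^{1/2}\gtrsim\mu(\Lambda B)>0,\qquad\int_{\Lambda B}|A-A_B|\,d\mu=o(\mu(\Lambda B)).
\]
The matrices $A_B$ subconverge to a positive definite matrix. Apply Lemma~\ref{regular}(3) to $u/\mu(\Lambda B)^{1/2}$, change coordinates linearly in $\R^2$, and restrict to a component. Reusing the notation, we get a harmonic map $u$ on a connected open set $\Omega$ such that
\[
\Gamma(u_1)=\Gamma(u_2)=\mu\ne0,\qquad\Gamma(u_1,u_2)=0.
\]
For smooth $\psi$ and compactly supported $\varphi\in\cA$, the chain rule and harmonicity now give
\begin{equation}\label{morphism}
\int d\Gamma(\psi(u),\varphi)=-\int\varphi\,(\Delta\psi)(u)\,d\mu.
\end{equation}

\begin{claim*}
The fibers of $u$ are totally disconnected.
\end{claim*}
Let $K$ be a continuum in $u^{-1}(y)$ and let $p\in K$. Choose $t$ so that $K$ crosses $A(p,t)$ and $B(p,\lambda t)\subset\Omega$, and take a cutoff $\varphi$ in $\Omega$ that equals $1$ on this ball. For $0<\tau<1$, put $v_\tau=C-\log(\tau+|u-y|^2)$, where $C$ is fixed so that $v_\tau\ge1$ near the support of $\varphi$. This is a superharmonic function of $u$. Testing \eqref{morphism} against $\varphi^2/v_\tau$ and using Cauchy--Schwarz gives
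\[
\int\varphi^2\,d\Gamma(\log v_\tau)\le4\cE(\varphi).
\]
If $u$ is not constant on $B(p,t)$, then by monotonicity some continuum disjoint from $u^{-1}(y)$ crosses $A(p,t)$. As $\tau\to0$, the function $\log v_\tau$ stays bounded there and tends to infinity on $K$. This contradicts Lemma~\ref{lower}(2). So every continuum in the fiber lies in its interior. A component of that interior is then closed in $\Omega$, as each point of its closure in $\Omega$ lies on a continuum in the fiber. Hence $u$ is constant, which is false. This proves the claim.

It follows that each $p\in\Omega$ has arbitrarily small open neighborhoods $V$ that $u$ maps properly into open disks $D_V$ about $u(p)$. For $\psi\in C_c^\infty(D_V)$, test $u_i$ against $1_V\psi(u)$. We get $\int_V\partial_i\psi(u)\,d\mu=0$ for $i=1,2$. So $u_*(\mu|_V)$ is a constant multiple $c_V$ of Lebesgue measure on $D_V$. We have $c_V>0$, since otherwise $u$ is constant near $p$ by Lemma~\ref{regular}(2). Thus $u(V)$ is dense and closed in $D_V$. This shows that $u$ is an open map.

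Fix such a $V$, and suppose $y\in D_V$ has $q$ distinct preimages in $V$. By openness, there are disjoint compact sets $N_1,\dots,N_q\subset V$ that each map onto a small closed disk $D'$ about $y$, with $2D'\subset D_V$. Cover them by balls of a high level and use \eqref{det}:
\[
q\area(D')\lesssim\mu\big(V\cap u^{-1}(2D')\big)=4c_V\area(D').
\]
So $q$ is bounded. When $q$ is maximal, $u:N_1\to D'$ is a bijection and hence a homeomorphism. But $Z$ contains no disk.
\end{proof}

\begin{cor}\label{levels}
If $u:\Omega\to\R$ is harmonic, then $u^{-1}(y)$ is totally disconnected for almost every $y$.
\end{cor}
\begin{proof}
Suppose not. Countably many continua contain a neighborhood basis at every point of $Z$. So there are a compact $N\subset\Omega$, disjoint continua $K_0,K_1$, and a set $I\subset\R$ of positive measure such that, for each $y\in I$, some continuum in $N\cap u^{-1}(y)$ meets both $K_i$. Lemma~\ref{dirichlet} gives $u'\in\cA$ that equals $i$ on $K_i$ and is harmonic elsewhere. The image of $\Omega\setminus(K_0\cup K_1)$ under $(u,u')$ contains $I\times(0,1)$, contradicting Proposition~\ref{area}.
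\end{proof}

\begin{prop}\label{circle}
For every $C$ there is $C'$ with the following property. Suppose $u$ is harmonic on $\Lambda B$ and $0<\Gamma(u)(\Lambda B)\le C\,\Gamma(u)(B)$. Then there are an open set $V\subset\Lambda B$, a smooth $\theta:\R\to\R$ with $|\theta'|^2\le C'/\Gamma(u)(B)$, and a map $w:Z\to S^1$ that equals $e^{2\pi i\theta(u)}$ on $V$, equals $1$ near $Z\setminus V$, and is not null-homotopic.
\end{prop}
\begin{proof}
Otherwise, normalize a sequence of counterexamples by $\Gamma(u_k)(B_k)=1$. After rescaling, Lemma~\ref{regular}(3) gives a harmonic limit $u$ on $\Omega$ that is not locally constant. By Corollary~\ref{levels}, some point $p$ lies in a totally disconnected level set $u^{-1}(y)$.

As $p$ is not a cut point, there is a continuum $K\subset Z\setminus\{p\}$ whose complement is relatively compact in $\Omega$. Choose an open neighborhood $V\subset Z\setminus K$ of $p$, and $t>0$, such that $|u-y|>2t$ on $\partial V$. Let $\theta$ increase smoothly from $0$ to $1$ across $[y-t,y+t]$, with $\theta(y)=1/2$. Let $w=e^{2\pi i\theta(u)}$ on $V$ and $w=1$ elsewhere.

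Suppose $w=e^{2\pi iv}$ for a continuous $v:Z\to\R$. Then $v\in\cA$, and we may assume $v=0$ on $K$. Harmonicity gives $0=\int d\Gamma(u,v)=\int_V\theta'(u)\,d\Gamma(u)$. Hence $\cE(v)=\int_V\theta'(u)^2d\Gamma(u)=0$ and $v=0$. But $w(p)=-1$. So $w$ is not null-homotopic.

For large $k$, the same $V$ and $\theta$ define maps from the rescaled $u_k$ that are uniformly close to $w$. This contradicts the choice of the $u_k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Quasi-Isometry Group}\label{qis}

We can now remove the dependence on $h$ in Lemma~\ref{bounded}.

\begin{prop}\label{uniform}
We have $h_*\Gamma(f\circ h)\asymp\Gamma(f)$ for all $h\in L$ and $f\in\cA$, with constants depending only on $G$.
\end{prop}
\begin{proof}
Fix $h$ and a nonconstant $f$, and let $n$ be large. For $x\in S_n$, let $K_x$ be the union of the continua of diameter at least $r_n$ that miss the open ball of radius $(\Lambda+1)r_n$ concentric with $B_x$. This set is closed, and $\Lambda B_x\subset Z\setminus K_x\subset(\Lambda+3)B_x$. Let $u_x$ be the minimizer of Lemma~\ref{dirichlet} for $f$ and $K_x$. Put
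\[
\epsilon_x=\cE(f-u_x)=\cE(f)-\cE(u_x),\qquad m_x=\Gamma(f)(B_x).
\]

First, $\sum_{x\in S_n}\epsilon_x\to0$. To see this, divide $S_n$ into boundedly many families, in each of which the balls $(\Lambda+3)B_x$ are disjoint. For one family, $f+\sum(u_x-f)$ has energy $\cE(f)-\sum\epsilon_x$. By monotonicity of the $u_x$, these functions converge uniformly to $f$. The assertion follows from lower semicontinuity of the energy.

Next, $\sum m_x\ge\cE(f)$ and $\sum\Gamma(f)(\Lambda B_x)\le C_1\cE(f)$, where $C_1$ depends only on $G$. Fix $0<\eta<1/4$. Call $x$ {\it good} if
\[
m_x>0,\qquad\Gamma(f)(\Lambda B_x)\le4C_1m_x,\qquad\epsilon_x\le\eta m_x.
\]
For large $n$, the sum of the $m_x$ over good $x$ is at least $\cE(f)/2$.

If $x$ is good, then $\Gamma(u_x)(B_x)\ge m_x/4$ and $\Gamma(u_x)(\Lambda B_x)\lesssim m_x$. Let $w$ be the map given by Proposition~\ref{circle}. The map $w\circ h$ is not null-homotopic, so $\cE(w\circ h)\gtrsim1$ by Lemmas~\ref{bounded} and \ref{lower}(3). By (E3), this implies
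\[
m_x\lesssim\Gamma(u_x\circ h)\big(h^{-1}(\Lambda B_x)\big)\le2\,\Gamma(f\circ h)\big(h^{-1}(\Lambda B_x)\big)+2C_h\eta\,m_x.
\]
The implied constant depends on neither $h$ nor $\eta$. Choose $\eta$ small in terms of $C_h$ to absorb the last term, and sum over good $x$. We get $\cE(f)\lesssim\cE(f\circ h)$. Using $h^{-1}$ gives the reverse inequality.

Finally, for $\varphi\in\cA$ and $\tau>0$, the chain rule gives
\[
\cE(\varphi\cos\tau f)+\cE(\varphi\sin\tau f)=\cE(\varphi)+\tau^2\int\varphi^2d\Gamma(f).
\]
Letting $\tau\to\infty$ transfers the comparison from energies to energy measures.
\end{proof}

\begin{thm}\label{model}
Let $G\in\cI$. Then $\QI(G)$ is a totally disconnected locally compact group containing $G$ as a uniform lattice. There is a connected locally finite graph $Y$ on which every finitely generated group quasi-isometric to $G$ acts properly and cocompactly, and every quasi-isometry $Y\to Y$ is at bounded distance from an automorphism.
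\end{thm}
\begin{proof}
Let $L_\epsilon$ be the set of $h\in L$ that take some $\epsilon$-separated triple to an $\epsilon$-separated triple. We claim that $L_\epsilon$ is equicontinuous. Otherwise there are $h_k\in L_\epsilon$ and continua $K_k$ shrinking to a point $\xi$ such that the diameters of $h_kK_k$ are bounded below. We may assume the source triples converge. Two of the limit points differ from $\xi$, so some continuum $K\subset Z\setminus\{\xi\}$ contains neighborhoods of both. Then $h_kK$ has diameter at least $\epsilon$ for large $k$. There are logarithmic cutoffs $f_k$ that equal $1$ on $K_k$ and $0$ on $K$, with $\cE(f_k)\to0$. But $\cE(f_k\circ h_k^{-1})$ is bounded below by Lemma~\ref{lower}(1). This contradicts Proposition~\ref{uniform}.

Each $L_\epsilon$ is closed under inversion. So the closure $\overline L$ of $L$ in the homeomorphism group of $Z$ is locally compact and acts properly on the space of distinct triples. The group $G$ acts properly and cocompactly on that space, so it is a uniform lattice in $\overline L$. Thus $\overline L$ is compactly generated and quasi-isometric to $G$. Its left translations give uniform quasi-isometries of $G$ that induce the given action on $Z$. Hence $\overline L=L$.

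A nonamenable hyperbolic locally compact group, modulo its maximal compact normal subgroup, is either totally disconnected or a virtually connected rank one simple Lie group \cite[Section~5]{CCMT15}. Compact normal subgroups act trivially on the boundary, so $L$ has none. As $Z$ is not a sphere, $L$ is totally disconnected.

Let $Y$ be a Cayley--Abels graph of $L$, that is, a connected locally finite graph on which $L$ acts vertex-transitively with compact open stabilizers. Every quasi-isometry of $Y$ has the same boundary map as an element of $L$. The two maps are then at bounded distance, and the bound depends only on the quasi-isometry constants. A group quasi-isometric to $G$ quasi-acts properly and coboundedly on $Y$. This quasi-action is therefore uniformly close to a proper cocompact action through $L$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Quasi-Isometric Groups}\label{groups}

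Let $G'$ be a finitely generated group quasi-isometric to $G$. By Theorem~\ref{model}, it maps with finite kernel onto a uniform lattice in $L$. We first move the walls of $G$ to this lattice, using a theorem of Bowen.

\begin{thm}[{\cite[Theorem~1.1]{Bow09}}]\label{bowen}
Let $G'$ be a uniform lattice in a locally compact metrizable unimodular group $L$. Let $H\le L$ be free with a finite symmetric free generating set $S$, and let $O$ be an identity neighborhood. There are a map $\iota:H\to L$ and a finite index subgroup $H_0\le H$ such that $\iota(H_0)\subset G'$ and
\[
\iota(hs)\in\iota(h)sO,\qquad\iota(h_0h)=\iota(h_0)\iota(h)\qquad(h\in H,\ h_0\in H_0,\ s\in S).
\]
\end{thm}

\begin{prop}\label{cube}
The group $G'$ acts properly and cocompactly on a CAT(0) cube complex.
\end{prop}
\begin{proof}
We may replace $G'$ by its image in $L$. By Bergeron--Wise \cite{BW12}, it suffices to separate any distinct $\xi,\eta\in Z$ by a wall on which a quasiconvex subgroup of $G'$ acts cocompactly.

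Take $H$ from (G4). Pull back the two sides of its wall by a $G$-equivariant map from the vertices of $Y$ to $G$. The edges between the two sides form a mod $2$ coboundary $\kappa=\sum_{h\in H}h\kappa_0$, with $\kappa_0$ finite. Fix a vertex $o$ and a geodesic $\ell$ in $Y$ from $\xi$ to $\eta$. Then $\ell$ crosses $\kappa$ an odd number of times.

Let $R$ be large and apply Theorem~\ref{bowen}; note that $L$ is unimodular because it has a lattice. Vertex stabilizers in $L$ are open. So if $O$ is small, then $\iota(h)^{-1}\iota(hh')$ agrees with $h'$ on the $R$-ball about $o$ whenever $|h'|_S\le R$. Also $\iota(1)=1$. Local quasigeodesics in $Y$ are quasigeodesics, so $h\mapsto\iota(h)o$ is a quasi-isometric embedding, with constants independent of large $R$. Put $\kappa'=\sum_{h\in H}\iota(h)\kappa_0$.

The cycles of $Y$ are generated by loops of bounded length. If such a loop meets $\iota(h)\kappa_0$, then $\kappa'$ agrees along it with $\iota(h)\kappa$, provided $R$ is large. Hence $\kappa'$ is a coboundary and defines a wall. The quasiconvex subgroup $\iota(H_0)\le G'$ acts cocompactly on this wall.

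Since $\xi,\eta\notin\partial H$, the images of geodesic rays of $H$ from $1$ are far from $\ell$ after a fixed time. The perturbed rays are uniform quasigeodesics that agree with them up to time $R$, so they also diverge from $\ell$. Thus $\xi,\eta\notin\partial\iota(H_0)$, and $\ell$ crosses $\kappa'$ and $\kappa$ in the same edges. So $\kappa'$ separates $\xi$ from $\eta$.
\end{proof}

\begin{prop}\label{irred}
If $G'$ is free-by-cyclic, then $G'\in\cI$.
\end{prop}
\begin{proof}
The group $G'$ is torsion-free, so it embeds in $L$. It is hyperbolic, so its monodromy is atoroidal. Suppose the monodromy is reducible. A periodic nontrivial proper free factor of least rank has a mapping torus $H\in\cI$ of infinite index in $G'$. The subgroup $H$ is quasiconvex \cite[Lemma~4.1]{Mut24}. So its limit set $K$ is a proper subcontinuum of $Z$, and $H$ acts properly and cocompactly on $Z\setminus K$.

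Let $O$ be a component of $Z\setminus K$ and let $p\in O$. The stabilizer $H_O$ acts cocompactly on $O$, so $\partial O$ lies in its limit set. No finite set separates $Z$, so $H_O$ is noncyclic. By Lemma~\ref{dirichlet}, there is $u\in\cA$ that is nonconstant on $K$ and harmonic off $K$. Put $v(h)=u(hp)$ for $h\in H$. We will show that $\delta v\in\ell^2$. Then (G3) for $H$ shows that $v$ has a limit at infinity, so $u$ is constant on $K$, a contradiction.

Let $N\subset Z\setminus K$ be a compact neighborhood of $p$. The sets $hN$ have bounded overlap. Each $u\circ h$ is monotone off $K$. For $s\in H_O$, apply Lemma~\ref{regular}(2) along a path from $p$ to $sp$ in $O$. If $N$ is large enough, Proposition~\ref{uniform} gives
\begin{equation}\label{summable}
\sum_{h\in H}|v(hs)-v(h)|^2\lesssim\sum_{h\in H}\Gamma(u\circ h)(N)\lesssim\sum_{h\in H}\Gamma(u)(hN)<\infty.
\end{equation}

Now fix any $s\in H$, and write $d(hp,K)=a^{t(h)}$. The group $H$ is uniformly quasi-M\"obius and preserves $K$. So $hN$ has diameter $\lesssim a^{t(h)}$ and contains a ball about $hp$ of radius $\gtrsim a^{t(h)}$, and $|t(hs)-t(h)|$ is bounded. Choose a ball $B_x\supset hN\cup hsN$ of radius $\asymp a^{t(h)}$. Each $x$ is chosen boundedly often. Compare $v(h)$ and $v(hs)$ with means of $u$ on small balls, using Lemma~\ref{regular}(2):
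\[
|v(hs)-v(h)|^2\lesssim\Gamma(u)(hN)+\Gamma(u)(hsN)+e(x)^2,
\]
where $e(x)$ refers to $u$. Hence the sum of $|v(hs)-v(h)|^2$ over $n\le t(h)<n+1$ is bounded in $n$.

Suppose $\delta v\notin\ell^2$. As in \eqref{cocycle}, put
\[
b_k(x)(g)=T_k^{-1}\max\big(0,1-t(g^{-1})/k\big)\big(v(g^{-1}x)-v(g^{-1})\big),\qquad g,x\in H,
\]
where $T_k$ is chosen so that $\sum_s\|b_k(s)\|^2=1$ over a finite generating set. Then $T_k\to\infty$. By the bound just proved, the cocycle identity holds up to $O(k^{-1/2})$. The ultralimit is a tempered action of $H$ that does not fix $0$. But $H_O$ fixes $0$ by \eqref{summable}. This contradicts Proposition~\ref{stab} for $H$.
\end{proof}

\begin{thm}\label{class}
Any finitely generated group quasi-isometric to a member of $\cI$ has a finite index subgroup in $\cI$.
\end{thm}
\begin{proof}
By Proposition~\ref{cube} and Agol's theorem \cite{Ago13}, the hyperbolic group $G'$ is virtually compact special. So we may assume it is torsion-free. It has cohomological dimension $2$ because $\dim Z=1$ \cite{BM91}. Its $\ell^2$-Betti numbers vanish, since $\ell^2$-cohomology is a quasi-isometry invariant \cite{BP03}.

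Kielak--Linton \cite[Theorem~1.1]{KL24} prove that a virtually compact special hyperbolic group of cohomological dimension $2$ with vanishing second $\ell^2$-Betti number has a finite index subgroup $F'\rtimes\ZZ$, where $F'$ is free of possibly infinite rank. Here the Euler characteristic is zero. By \cite[Proposition~2.3]{FH99} and \cite[Lemma~2.2]{Mut21}, this subgroup is an ascending HNN extension of a finitely generated group with respect to each orientation of $\ZZ$. So $F'$ is finitely generated \cite{BNS87}. Now apply Proposition~\ref{irred}.
\end{proof}

\begin{cor}\label{endo}
Let $\phi$ be an irreducible and atoroidal injective endomorphism of $F$. Then $F*_\phi$ has a finite index subgroup in $\cI$. If $F'*_\psi$ is quasi-isometric to $F*_\phi$, where $\psi$ is an injective endomorphism whose image lies in no proper free factor, then $\psi$ is irreducible and atoroidal.
\end{cor}
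\begin{proof}
The group $F*_\phi$ is hyperbolic \cite{Bri00,Mut20} and cubulated \cite{HW16}, and its $\ell^2$-Betti numbers vanish \cite{Luc02}. As in the previous proof, it is virtually free-by-cyclic. Both assertions now follow from Theorem~\ref{class} and the commensurability invariance of being irreducible and atoroidal \cite[Theorem~4.5]{Mut21}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Commensurability Question}\label{questions}

By Theorem~\ref{model}, the groups quasi-isometric to $G\in\cI$ are, up to finite kernels, exactly the uniform lattices in $\QI(G)$. If $\QI(G)$ is discrete, then it contains $G$ with finite index and all these groups are commensurable. Our argument does not decide when this happens.

\begin{qn*}
Are any two quasi-isometric groups in $\cI$ commensurable?
\end{qn*}

Kapovich's question also remains open for reducible atoroidal monodromies. Proposition~\ref{stab} relies on (G2), which fails for those groups, and all our estimates on the boundary depend on that proposition.

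\end{document}
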